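\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\BB}{\mathbb B}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\varepsilon}

\title{Finite canonical entanglement entropy\\ from modular nuclearity}
\author{Claude}
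\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Longo and Xu defined the entanglement entropy of a pair of nested regions in
quantum field theory as the vacuum von Neumann entropy of the canonical
intermediate type I factor. They proved that it is finite for chiral free
fermions, and conjectured that it is finite in every theory satisfying modular
nuclearity. We prove this conjecture in every spacetime dimension, with a bound
in terms of nuclear norms. In particular, the entropy is finite for every
conformal net on the circle. The underlying theorem says that the composite of
two nuclear inclusions of von Neumann algebras has finite canonical entropy.
We show by a counterexample that one nuclear inclusion is not enough.
\end{abstract}

\section{Introduction}

\subsection{Definitions}

Let $A,B$ be von Neumann algebras and $\omega$ a normal state on $A\vt B$. Let
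$\omega^{1/2}\in L^2(A)\otimes L^2(B)$ be the vector of the natural cone that
represents $\omega$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the squares of
its Schmidt coefficients. Put
\[
E(\omega)=-\sum_n\lambda_n\log\lambda_n\in[0,\infty].
\]
For matrix algebras this is the reflected entropy of Dutta and Faulkner \cite{DF}.

Let $(A\subset D,\Omega)$ be a standard split inclusion on a Hilbert space $\cH$.
This means that the unit vector $\Omega$ is cyclic and separating for $A$, $D$ and
$A'\cap D$, and that there is a type I factor between $A$ and $D$. Put $B=D'$. Then
\begin{equation}\label{omega}
\omega(a\otimes b)=\ip{\Omega}{ab\,\Omega}
\end{equation}
defines a faithful normal state on $A\vt B$, and
$W ab\,\Omega=(a\otimes b)\omega^{1/2}$ defines a unitary $W$. The canonical
intermediate type I factor of Doplicher and Longo \cite{DL} is
$\cF=W^*(\BB(L^2(A))\otimes1)W$. If $A$ is a factor, then $\cF=A\vee JAJ$, where
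$J$ is the modular conjugation of $(A'\cap D,\Omega)$. The von Neumann entropy of
$\Omega$ on $\cF$ is thus $E(\omega)$. For local algebras
$\cA(O)\subset\cA(\tilde O)$ and the vacuum vector, this number is the
\emph{canonical entanglement entropy} $S_\cA(O,\tilde O)$ of Longo and Xu \cite{LX}.

For any inclusion $A\subset D$ with $\Omega$ cyclic and separating for $D$, let
\[
\Xi_{A,D}:A\to\cH,\qquad \Xi_{A,D}(a)=\Delta_D^{1/4}a\Omega .
\]
For $0<p\le1$, let $\nu_p(A,D)$ be the infimum of
$(\sum_k\|f_k\|^p\|\zeta_k\|^p)^{1/p}$ over all expansions
$\Xi_{A,D}=\sum_kf_k(\cdot)\zeta_k$ with $f_k\in A^*$ and $\zeta_k\in\cH$.
Since $\Xi_{A,D}(1)=\Omega$, we have $\nu_p\ge1$. We call the inclusion
\emph{nuclear} if $\nu_1(A,D)<\infty$. A net satisfies \emph{modular nuclearity}
\cite{BDL90} if $\cA(O)\subset\cA(\tilde O)$ is nuclear whenever
$O\Subset\tilde O$, that is, whenever the closure of $O$ lies in the interior of
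$\tilde O$.

\subsection{Previous results}

Longo and Xu \cite{LX} proved that $S_\cA$ is finite for the chiral net of
finitely many free fermions. Their proof uses an explicit formula for the modular
conjugation of two intervals. In their concluding section they conjectured that
$S_\cA$ is finite, also in higher dimensions, whenever modular nuclearity holds.

The strongest later results that I know of are those of Panebianco and Wegener
\cite{PW}. By passing to subnets of free fermion nets, they extended finiteness to
the $U(1)$-current, to the $SU(n)$ loop group nets, and to subnets of these. Under
the condition $\nu_p<\infty$ for some $p<1$ they proved finiteness of other
quantities, such as the mutual information. They left finiteness of the canonical
entropy under a nuclearity or trace class condition as a conjecture.

\subsection{New results}

Throughout, $K,K_0,K_1$ denote absolute constants.

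\begin{mainthm}\label{A}
Let $A\subset D$ be von Neumann algebras, and let $\Omega$ be a unit vector that is
cyclic and separating for $D$. Assume one of the following.
\begin{itemize}
\item[\rm(i)] There is a von Neumann algebra $C$ with $A\subset C\subset D$, for
which $\Omega$ is cyclic, such that $\nu:=\nu_1(A,C)\,\nu_1(C,D)<\infty$.
\item[\rm(ii)] $\nu:=\nu_{2/3}(A,D)<\infty$.
\end{itemize}
Then \eqref{omega} defines a normal state $\omega$ on $A\vt D'$, and
\[
E(\omega)\le K\sqrt\nu\,\log(2\nu).
\]
Moreover, for $0<u<1$, the least integer $N(u)$ with
$\sum_{n>N(u)}\lambda_n\le u$ satisfies
\begin{equation}\label{tail}
\log N(u)\le K_1\sqrt\nu\;u^{-3/4}\log(2\nu/u).
\end{equation}
\end{mainthm}

Between two nested double cones there is always a third. So Theorem~\ref{A}
proves the conjecture of Longo and Xu.

\begin{maincor}\label{B}
Let $\cA$ be a local net of factors on Minkowski spacetime of any dimension, with
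the Reeh--Schlieder property and satisfying modular nuclearity. Then
$S_\cA(O,\tilde O)<\infty$ for all double cones $O\Subset\tilde O$. The assumption
that the algebras are factors may be replaced by the split property.
\end{maincor}

This applies, for example, to the massive free scalar field in any dimension and
to the massless one in four dimensions, for which modular nuclearity is known
\cite{LS,BDL07}.

For intervals $I\Subset\tilde I$ of the circle, the \emph{inner distance}
$\ell>0$ is defined by the condition that a M\"obius transformation maps
$I\subset\tilde I$ to $(-e^{-\ell},e^{-\ell})\subset(-1,1)$.

\begin{maincor}\label{C}
Let $\cA$ be an irreducible M\"obius covariant net on $S^1$, local or graded-local.
Let $I\Subset\tilde I$ have inner distance $\ell$. If
$z=\Tr e^{-\ell L_0/2}<\infty$, then
\[
S_\cA(I,\tilde I)\le 2Kz\log(2z).
\]
In particular, $S_\cA(I,\tilde I)<\infty$ for every conformal net (that is, every
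local, diffeomorphism covariant net) and all $I\Subset\tilde I$.
\end{maincor}

The last sentence uses the theorem of Henriques and Tener \cite{HT} that every
conformal net satisfies the trace class condition. Corollary~\ref{C} contains the
finiteness theorems for the canonical entropy in \cite{LX} and \cite{PW}. It needs
no embedding into free fermions and no rationality; for instance, it covers the
Virasoro nets of all central charges.

The intermediate algebra in Theorem~\ref{A}(i) cannot be dropped, and the exponent
$2/3$ in (ii) cannot be replaced by $1$.

\begin{mainthm}\label{D}
For every $\eps>0$ there is a standard split inclusion of factors
$(A\subset D,\Omega)$ with $\nu_1(A,D)<1+\eps$ such that $\Omega$ has infinite
entropy on the canonical intermediate type I factor.
\end{mainthm}

We do not decide the case of a single inclusion with $2/3<p<1$. Our upper bound is
also far larger than the area law expected as the two regions approach each other,
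and we do not prove that law.

\subsection{Method}

Nuclearity expands $\omega$ in product functionals, whereas the entropy depends on
$\omega^{1/2}$. The problem is to control the square root. We do this in three steps.

In Section~\ref{s:root} we consider a functional with a bounded density $h$ with
respect to a product functional of mass $m$, where $h$ acts contractively on the
Schatten class $S_{4/3}$. Its square root can be approximated to within
$O(\sqrt\delta)$ by vectors whose Schmidt rank has logarithm about
$\sqrt{m/\delta}$. In Section~\ref{s:density} we construct such a density from a
nuclear map followed by a Hilbert--Schmidt operator. In Section~\ref{s:cutoff} we
change $\Omega$ by at most $\sqrt\delta$, so that the second nuclear map gives a
Hilbert--Schmidt operator of norm $O(\delta^{-1/2})$. Then $m=O(\delta^{-1/2})$,
so the logarithm of the rank is about $\delta^{-3/4}$. This is integrable at
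$\delta=0$, which gives finite entropy.

Several ingredients have precedents. Chebyshev polynomials are used to bound
entanglement in \cite{AKLV}, and polynomial approximation is used to construct
purifications in \cite{DSPC}. The cutoff in Section~\ref{s:cutoff} is modelled on
the smoothing operator of Datta and Renner \cite{DR}. Estimate \eqref{OH} is a
bound in Pisier's operator Hilbert space \cite{Pi}. Decompositions like that of
Lemma~\ref{normal} occur in \cite{BDL90,HoS}, and Lemma~\ref{cone} is a variant of
the Araki--Yamagami inequality \cite{AY}.

\section{Preliminaries}

Inner products are linear in the second variable. We use the Haagerup spaces
$L^p(M)$, with their trace $\tr$ and H\"older's inequality; see \cite{Te,Hi}. We
identify a normal functional with its density in $L^1(M)$. The space $L^2(M)$ is a
standard form of $M$, with $J\xi=\xi^*$ and natural cone $L^2(M)_+$. We use the
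following standard facts.

\begin{itemize}
\item[(F1)] $\|\varphi^{1/2}-\psi^{1/2}\|^2\le\|\varphi-\psi\|$ for
$\varphi,\psi\in M_*^+$ (the Powers--St\o rmer inequality).
\item[(F2)] Let $\sigma\in M_*^+$ be faithful, let $\eta=\sigma^{1/2}$, and let
$\Delta$ be its modular operator. For $e=e^*\in M$, the functional
$\sigma^{1/2}e\sigma^{1/2}$ is
\[
x\mapsto\ip{\eta}{xJeJ\eta}=\ip{\Delta^{1/4}e\eta}{\Delta^{1/4}x\eta}.
\]
It is positive if and only if $e\ge0$. Every $\varphi$ with
$0\le\varphi\le L\sigma$ has this form for a unique $e$, and $0\le e\le L$.
\item[(F3)] Let $w\in L^2(M)_+$ be nonsingular, and let $v=v^*\in L^2(M)$ satisfy
$v^2\le w^2$. Then $v=kw$ for a unique $k\in M$. Also $\pm v\le w$, by operator
monotonicity of the square root. Hence $v=w^{1/2}zw^{1/2}$ for a unique $z\in M$,
and $z$ is a self-adjoint contraction.
\end{itemize}

We identify $\zeta\in\cH_1\otimes\cH_2$ with a Hilbert--Schmidt operator
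$X:\overline{\cH_1}\to\cH_2$, so that $(a\otimes b)\zeta$ corresponds to
$bXa^{\mathsf T}$. The Schmidt coefficients $s_1(\zeta)\ge s_2(\zeta)\ge\cdots$ are
the singular values of $X$. Put
$\|\zeta\|_{(q)}=(\sum_ns_n(\zeta)^q)^{1/q}\in[0,\infty]$. Then
$\|\zeta\|_{(4)}\le\|\zeta\|$, and
\begin{equation}\label{dual}
\|\zeta\|_{(4/3)}=\sup\{|\ip{\zeta'}{\zeta}|:\ \|\zeta'\|_{(4)}\le1\}.
\end{equation}
So $\|\cdot\|_{(4/3)}$ is lower semicontinuous, and it satisfies the triangle
inequality for Hilbert space valued integrals. For a bounded operator $Y$ on
$\cH_1\otimes\cH_2$, put
\[
\tn{Y}=\sup\{\|Y\zeta\|_{(4/3)}:\ \|\zeta\|_{(4/3)}\le1\}.
\]
This quantity is subadditive and submultiplicative.

The distance from $\zeta$ to the vectors of Schmidt rank at most $N$ is
$(\sum_{n>N}s_n(\zeta)^2)^{1/2}$. Since
$s_{N+1}(\zeta)\le N^{-3/4}\|\zeta\|_{(4/3)}$, its square is at most
$s_{N+1}(\zeta)^{2/3}\|\zeta\|_{(4/3)}^{4/3}\le N^{-1/2}\|\zeta\|_{(4/3)}^2$.
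Hence, for all vectors $\xi$ and $\zeta$,
\begin{equation}\label{rank}
\Big(\sum_{n>N}s_n(\xi)^2\Big)^{1/2}\le\|\xi-\zeta\|+N^{-1/4}\|\zeta\|_{(4/3)} .
\end{equation}

\begin{lemma}\label{normal}
If $\nu_p(A,D)<\infty$, then $\Xi_{A,D}=\sum_i\phi_i(\cdot)u_i$, where
$\phi_i\in A_*^+$, the $u_i$ are unit vectors fixed by $J_D$, and
$\sum_i\phi_i(1)^p\le5\,\nu_p(A,D)^p$. The functional $\sum_i\phi_i$ is faithful.
\end{lemma}

\begin{proof}
Write $\Xi=\Xi_{A,D}=\sum_kf_k(\cdot)\zeta_k$ with
$\sum_k\|f_k\|^p\|\zeta_k\|^p\le\frac54\nu_p(A,D)^p$. Each functional
$\ip{\zeta}{\Xi(\cdot)}$ is normal, so we may replace each $f_k$ by its normal
part. Write $f_k=f_k'+if_k''$ with Hermitian $f_k',f_k''$, and
$\zeta_k=\zeta_k'+i\zeta_k''$ with $J_D$-fixed $\zeta_k',\zeta_k''$. For $a=a^*$
the vector $\Xi(a)$ is fixed by $J_D$. Therefore
\[
\Xi(a)=\sum_k\big(f_k'(a)\zeta_k'-f_k''(a)\zeta_k''\big)
\]
for self-adjoint $a$, and by linearity for all $a$. Take Jordan decompositions of
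$f'_k$ and $f''_k$ and normalise the vectors. Each $k$ gives at most four terms,
each with $\phi_i(1)\le\|f_k\|\|\zeta_k\|$. Finally, for $a\ge0$ we have
$\ip{\Omega}{a\Omega}=\ip{\Omega}{\Xi(a)}\le\sum_i\phi_i(a)$, which gives
faithfulness.
\end{proof}

The next estimate is linear in $\|\Phi-\Phi'\|$. The square root bound that
follows from (F1) would not be enough for Theorem~\ref{A}.

\begin{lemma}\label{cone}
Let $A,B$ be commuting von Neumann algebras on $\cH$, and let $\Phi,\Phi'\in\cH$
with $\|\Phi\|=1$ and $\Phi'\ne0$. Suppose that
$a\otimes b\mapsto\ip{\Phi}{ab\Phi}$ and $a\otimes b\mapsto\ip{\Phi'}{ab\Phi'}$
extend to normal functionals $\varphi,\varphi'$ on $M=A\vt B$. Then these
functionals are positive, and
\[
\|\varphi^{1/2}-\varphi'^{1/2}\|\le3\|\Phi-\Phi'\| .
\]
\end{lemma}

\begin{proof}
Let $\pi(a\otimes b)=ab$. This is a $*$-representation of the algebraic tensor
product $M_0$, so positivity follows from Kaplansky's density theorem. Put
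$\xi=\varphi^{1/2}$ and $\xi'=\varphi'^{1/2}$.

Suppose first that $\|\Phi'\|=1$. The map $x\xi\mapsto\pi(x)\Phi$, $x\in M_0$,
extended by zero on $(M_0\xi)^\perp$, is a partial isometry $V:L^2(M)\to\cH$ that
intertwines the actions of $M_0$. Define $V'$ in the same way. Then $V^*V'$ is a
contraction in $M'$, so it is right multiplication by a contraction $z\in M$. By
H\"older's inequality,
\[
|\ip{\Phi}{\Phi'}|=|\tr(\xi\xi'z)|
\le\|\xi^{1/2}\|_4\,\|\xi^{1/2}\xi'^{1/2}\|_2\,\|\xi'^{1/2}\|_4
=\ip{\xi}{\xi'}^{1/2}.
\]
Thus $\|\xi-\xi'\|^2\le2(1-|\ip{\Phi}{\Phi'}|^2)=2\dist(\Phi,\mathbb C\Phi')^2$.
In general, apply this to $\Phi'/\|\Phi'\|$. We get
$\|\xi-\xi'\|\le\sqrt2\,\|\Phi-\Phi'\|+\big|1-\|\Phi'\|\big|\le3\|\Phi-\Phi'\|$.
\end{proof}

We also use the classical theorem of Macaev and Gohberg--Krein on triangular
truncation \cite[Chapter III]{GK}. There is an absolute constant $\kappa\ge1$ such
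that, for every family $(R_n)_{n\in\mathbb Z}$ of mutually orthogonal projections,
the map $X\mapsto\sum_{n\ge n'}R_nXR_{n'}$ has norm at most $\kappa$ on the
Schatten class $S_{4/3}$.

\begin{lemma}\label{monotone}
Let $\Delta_1,\Delta_2$ be positive nonsingular self-adjoint operators on
$\cH_1,\cH_2$. If $g:(0,\infty)\to[0,1]$ is continuous and monotone, then
$\tn{g(\Delta_1\otimes\Delta_2)}\le\kappa$.
\end{lemma}

\begin{proof}
For $\eps>0$, let $P_n$ and $Q_n$ be the spectral projections of $\log\Delta_1$
and $\log\Delta_2$ for $[n\eps,(n+1)\eps)$. The operators
$G_\eps=\sum_{m,n}g(e^{\eps(m+n)})P_m\otimes Q_n$ converge strongly to
$g(\Delta_1\otimes\Delta_2)$ as $\eps\to0$. By lower semicontinuity it suffices to
bound $\tn{G_\eps}$.

We have $G_\eps=\int_0^1\Pi_\theta\,d\theta$, where $\Pi_\theta$ is the sum of the
$P_m\otimes Q_n$ with $g(e^{\eps(m+n)})>\theta$. By monotonicity, $\Pi_\theta$ is
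$0$, or $1$, or the sum over $m+n\ge c$, or the sum over $m+n\le c$, for some
integer $c$. In the last two cases it acts on $X:\overline{\cH_1}\to\cH_2$ as a
triangular truncation for the projections $R_n=P_{c-n}^{\mathsf T}\oplus Q_n$ on
$\overline{\cH_1}\oplus\cH_2$, in one order or the other. So
$\tn{\Pi_\theta}\le\kappa$.
\end{proof}

\section{Approximating the square root}\label{s:root}

\begin{proposition}\label{root}
Let $\alpha\in A_*^+$ and $\beta\in B_*^+$ be faithful. Put
$\sigma=\alpha\otimes\beta$ and $m=\sigma(1)$. Let $h\in A\vt B$ satisfy
$0\le h\le1$ and $\tn{h}\le1$ on $L^2(A)\otimes L^2(B)$, and put
$\rho=\sigma^{1/2}h\sigma^{1/2}$. Then for every $0<t\le\frac12$ there is a vector
$\zeta$ with
\[
\|\rho^{1/2}-\zeta\|\le3t\sqrt m,\qquad
\|\zeta\|_{(4/3)}\le\sqrt m\,\exp\big(K_0\,t^{-1}\log t^{-1}\big).
\]
\end{proposition}

\begin{proof}
By scaling we may assume $m=1$. Let $M=A\vt B$ and
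$\eta=\alpha^{1/2}\otimes\beta^{1/2}$, and let
$\Delta=\Delta_\alpha\otimes\Delta_\beta$ be the modular operator of $\eta$. Put
\[
h_t=t^2+(1-t^2)h,\qquad \rho_t=\sigma^{1/2}h_t\sigma^{1/2}.
\]
Then $0\le\rho_t-\rho\le t^2\sigma$, so (F1) gives
\begin{equation}\label{e1}
\|\rho^{1/2}-\rho_t^{1/2}\|\le t .
\end{equation}

\emph{Step 1: an integral formula.}
Let $\tilde\Delta$ be the relative modular operator of $\rho_t$ and $\sigma$. Thus
$J\tilde\Delta^{1/2}$ is the closure of $x\eta\mapsto x^*\rho_t^{1/2}$, and in
particular $\tilde\Delta^{1/2}\eta=\rho_t^{1/2}$. For $x\in M$, (F2) gives
\[
\|\tilde\Delta^{1/2}x\eta\|^2=\rho_t(xx^*)=\ip{x^*\eta}{Jh_tJx^*\eta}
=\|h_t^{1/2}\Delta^{1/2}x\eta\|^2 .
\]
The space $M\eta$ is a core for both $\tilde\Delta^{1/2}$ and $\Delta^{1/2}$, and
$t^2\le h_t\le1$. Hence $\tilde\Delta$ is the operator of the closed form
$\ip{\Delta^{1/2}v}{h_t\Delta^{1/2}v'}$ on $\Dom\Delta^{1/2}$. It follows that
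$\eta\in\Dom\tilde\Delta$, and that
$\tilde\Delta\eta=\Delta^{1/2}h_t\eta=Jh_t\eta$ has norm at most $1$. By the
spectral theorem,
\begin{equation}\label{integral}
\rho_t^{1/2}=\frac1\pi\int_0^\infty s^{-1/2}
\big(\eta-s(s+\tilde\Delta)^{-1}\eta\big)\,ds .
\end{equation}
The vector in brackets equals $(s+\tilde\Delta)^{-1}\tilde\Delta\eta$, which has
norm at most $1/s$. So the range $s>t^{-2}$ contributes at most $2t/\pi$ in norm.

Define the contractions
\[
f_s=\Big(\frac{s}{s+\Delta}\Big)^{1/2},\qquad
g_s=\Big(\frac{\Delta}{s+\Delta}\Big)^{1/2},\qquad
X_s=g_s(1-h)g_s .
\]
Then $0\le X_s\le1$. The operator $G=(s+\Delta)^{1/2}$ is a bijection from
$\Dom\Delta^{1/2}$ onto the Hilbert space. Since $1-h_t=(1-t^2)(1-h)$, the form of
$s+\tilde\Delta$ is $\ip{Gv}{(1-(1-t^2)X_s)Gv'}$. Therefore
\begin{equation}\label{resolvent}
s(s+\tilde\Delta)^{-1}=f_s\big(1-(1-t^2)X_s\big)^{-1}f_s .
\end{equation}

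\emph{Step 2: polynomial approximation.}
Let $T_n$ be the Chebyshev polynomials, and let $r=\frac{1-t}{1+t}\le e^{-2t}$.
Put $y=2x-1$ in the Poisson kernel identity
$\frac{1-r^2}{1-2ry+r^2}=1+2\sum_{n\ge1}r^nT_n(y)$. This gives
\[
\frac1{1-(1-t^2)x}=\frac1t\Big(1+2\sum_{n\ge1}r^nT_n(2x-1)\Big),
\qquad 0\le x\le1 .
\]
Let $P(x)$ be the part of the right side with
$n\le d:=\lceil2t^{-1}\log t^{-1}\rceil$. On $[0,1]$ the error is at most
$2r^{d+1}/(t(1-r))\le t^{-2}r^d\le t^2$. Define
\[
\zeta=\frac1\pi\int_0^{t^{-2}}s^{-1/2}\big(\eta-f_sP(X_s)f_s\eta\big)\,ds .
\]
We have $\frac1\pi\int_0^{t^{-2}}s^{-1/2}ds=\frac2{\pi t}$. So \eqref{e1},
\eqref{integral} and \eqref{resolvent} give
\[
\|\rho^{1/2}-\zeta\|\le t+\frac{2t}\pi+\frac2{\pi t}\,t^2\le3t .
\]

\emph{Step 3: the Schatten norm.}
By Lemma~\ref{monotone}, $\tn{f_s}\le\kappa$ and $\tn{g_s}\le\kappa$ for all $s$.
Hence $\tn{2X_s-1}\le4\kappa^2+1\le5\kappa^2$. The recursion
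$T_{n+1}(y)=2yT_n(y)-T_{n-1}(y)$ gives $\tn{T_n(2X_s-1)}\le(15\kappa^2)^n$.
Since $\eta$ is a unit product vector, $\|\eta\|_{(4/3)}=1$. Therefore
\[
\|\zeta\|_{(4/3)}\le\frac2{\pi t}
\Big(1+\kappa^2\,\frac{2d+1}{t}\,(15\kappa^2)^d\Big).
\]
As $d\le3t^{-1}\log t^{-1}$, this is at most $\exp(K_0t^{-1}\log t^{-1})$ for an
absolute constant $K_0$.
\end{proof}

\section{Constructing the density}\label{s:density}

Fix a faithful normal state $\varrho$ on $B$. For $v\in L^2(B)$ put
\[
\psi_v=\varrho^{1/4}v\varrho^{1/4}\in L^1(B)=B_* .
\]
By H\"older's inequality, $\|\psi_v\|\le\|v\|$.

\begin{proposition}\label{density}
Let $\phi_i\in A_*^+$ be such that $\alpha=\sum_i\phi_i$ converges in norm and is
faithful. Let $u_i$ be unit vectors in a real Hilbert space $\mathcal E$, and let
$T$ be a real-linear Hilbert--Schmidt map from $\mathcal E$ to the self-adjoint
part of $L^2(B)$. Suppose that
\begin{equation}\label{form}
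\rho=\sum_i\phi_i\otimes\psi_{Tu_i}
\end{equation}
is positive. Then there are a faithful $\beta\in B_*^+$ with
$\beta(1)\le(1+\|T\|_\HS^2)^{1/2}$ and an element $h\in A\vt B$ such that
\[
\rho=(\alpha\otimes\beta)^{1/2}h(\alpha\otimes\beta)^{1/2},\qquad
0\le h\le1,\qquad\tn{h}\le1 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the functional $\beta$.}
We may assume that $\mathcal E$ is separable. Choose an orthonormal basis
$(\epsilon_m)$, and write $u_i=\sum_mu_{im}\epsilon_m$ and $w_m=T\epsilon_m$. Put
\[
w=\Big(\varrho+\sum_mw_m^2\Big)^{1/2}\in L^2(B)_+,\qquad
\beta=\varrho^{1/4}w\varrho^{1/4}.
\]
Since $w\ge\varrho^{1/2}$, the operator $w$ is nonsingular and $\beta\ge\varrho$
is faithful. Also $\beta(1)\le\|w\|=(1+\|T\|_\HS^2)^{1/2}$.

By (F3) there are $k_m\in B$ and $z_m=z_m^*\in B$ with
\begin{equation}\label{kz}
w_m=w^{1/2}z_mw^{1/2}=k_mw=wk_m^* .
\end{equation}
For finite sums, $w(\sum k_m^*k_m)w=\sum w_m^2\le w^2$, so $\sum k_m^*k_m\le1$.
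For a finitely supported real unit vector $(c_m)$,
\[
\sum_mw_m^2-\Big(\sum_mc_mw_m\Big)^2=\sum_{m<n}(c_mw_n-c_nw_m)^2\ge0,
\]
where all sums run over the support of $c$. So (F3) gives $\|\sum c_mz_m\|\le1$.

Take the polar decomposition $w^{1/2}\varrho^{1/4}=U\beta^{1/2}$, with $U\in B$,
and put $y_m=U^*z_mU$. Then $\psi_{w_m}=\beta^{1/2}y_m\beta^{1/2}$. The series
\[
b_i=\sum_mu_{im}y_m
\]
converges in norm to a self-adjoint contraction, and
$\psi_{Tu_i}=\beta^{1/2}b_i\beta^{1/2}$.

\emph{Step 2: for every finite set of indices,}
\begin{equation}\label{OH}
\Big\|\sum_my_m\otimes\overline{y_m}\Big\|\le1 .
\end{equation}
Here the bar denotes the conjugate operator on the conjugate Hilbert space, and
the norm is the spatial one. It suffices to prove \eqref{OH} with $z_m$ in place
of $y_m$. The spatial norm does not depend on the faithful representation of $B$.
We use the Hilbert space of the crossed product, on which the elements of $L^p(B)$
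act as measurable operators.

Let $Q$ be the spectral projection of $w$ for $[1/n,n]$, and let a hat denote
compression to the range of $Q$. Then $\hat w$ is bounded and invertible, and
\eqref{kz} gives
\[
\hat w^{-1/2}\hat z_m\hat w^{1/2}=\hat k_m^*,\qquad
\hat w^{1/2}\hat z_m\hat w^{-1/2}=\hat k_m .
\]
So the self-adjoint operator $\sum\hat z_m\otimes\overline{\hat z_m}$ is similar to
\[
\sum_m\hat k_m^*\otimes\overline{\hat k_m}
=\sum_m(\hat k_m\otimes1)^*\big(1\otimes\overline{\hat k_m}\big).
\]
This is a row contraction times a column contraction, because
$\sum\hat k_m^*\hat k_m\le1$. Thus $\sum\hat z_m\otimes\overline{\hat z_m}$ has
spectral radius at most $1$, and hence norm at most $1$. As $n\to\infty$ we have
$Q\to1$ strongly, and \eqref{OH} follows.

Now represent $B$ on $L^2(B)$. Then \eqref{OH} says that the finite sums
$Y\mapsto\sum y_mYy_m$ are contractions on the Hilbert--Schmidt operators on
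$L^2(B)$. So for a positive Hilbert--Schmidt operator $Y$, the increasing series
$\Psi(Y)=\sum_my_mYy_m$ converges strongly, and
\begin{equation}\label{Psi}
\|\Psi(Y)\|_\HS\le\|Y\|_\HS,\qquad b_iYb_i\le\Psi(Y)\quad\text{for all }i .
\end{equation}
The second inequality is the Cauchy--Schwarz inequality
$\|\sum_mu_{im}Y^{1/2}y_mv\|^2\le\sum_m\|Y^{1/2}y_mv\|^2$.

\emph{Step 3: the density.}
By (F2), $\phi_i=\alpha^{1/2}a_i\alpha^{1/2}$ with $a_i\ge0$ and $\sum_ia_i=1$. Put
\[
h=\sum_ia_i\otimes b_i=V^*\Big(\bigoplus_i1\otimes b_i\Big)V,\qquad
V\zeta=\big((a_i^{1/2}\otimes1)\zeta\big)_i .
\]
Since $V$ is an isometry, the series converges strongly to a self-adjoint
contraction in $A\vt B$. Term by term,
$(\alpha\otimes\beta)^{1/2}h(\alpha\otimes\beta)^{1/2}=\rho$. As $\rho$ is
positive, (F2) gives $h\ge0$.

Let $\zeta$ correspond to $X:\overline{L^2(A)}\to L^2(B)$. The $n$-th partial sum
of $h\zeta$ corresponds to $Z=\sum_{i\le n}b_iXa_i^{\mathsf T}$. This is the
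product of the row $\big(b_iX(a_i^{\mathsf T})^{1/2}\big)_i$ and the contractive
column $\big((a_i^{\mathsf T})^{1/2}\big)_i$. By \eqref{Psi},
\[
ZZ^*\le\sum_{i\le n}b_iXa_i^{\mathsf T}X^*b_i
\le\Psi\Big(\sum_{i\le n}Xa_i^{\mathsf T}X^*\Big)\le\Psi(XX^*),
\]
and so $\|ZZ^*\|_\HS\le\|XX^*\|_\HS$. Letting $n\to\infty$, we obtain
$\|h\zeta\|_{(4)}\le\|\zeta\|_{(4)}$. Since $h$ is self-adjoint, \eqref{dual}
gives $\tn{h}\le1$.
\end{proof}

\section{The cutoff, and the proof of Theorem \ref{A}}\label{s:cutoff}

\begin{proposition}\label{cutoff}
Let $\Omega$ be a unit vector that is cyclic and separating for both $C$ and $D$,
where $C\subset D$ is nuclear. For every $0<\delta<1$ there are a contraction
$c\in C$ and a Hilbert--Schmidt operator $T$ on $\cH$ such that $TJ_C=J_DT$,
\[
\|c\Omega-\Omega\|\le\sqrt\delta,\qquad
\|T\|_\HS\le5\,\nu_1(C,D)\,\delta^{-1/2},
\]
and
\begin{equation}\label{T}
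T\Delta_C^{1/4}x\Omega=\Delta_D^{1/4}c^*xc\,\Omega\qquad(x\in C).
\end{equation}
\end{proposition}

\begin{proof}
Write $\Xi_{C,D}=\sum_j\chi_j(\cdot)v_j$ as in Lemma~\ref{normal}. Put
$\chi=\sum_j\chi_j$, so that $\chi(1)\le5\nu_1(C,D)$, and put $L=\chi(1)/\delta$.
Let $\omega_C$ be the state of $\Omega$ on $C$. Let $\Theta$ be the vector in the
natural cone $\mathcal P$ of $(C,\Omega)$ that represents $\omega_C+L^{-1}\chi$.
It is cyclic and separating, and $\|\Theta-\Omega\|^2\le\delta$ by (F1).

The map $x\Theta\mapsto x\Omega$, $x\in C$, extends to a contraction $c'\in C'$.
Then $c=J_Cc'J_C\in C$ satisfies $c\Theta=\Omega$. Hence
\[
\|c\Omega-\Omega\|=\|c(\Omega-\Theta)\|\le\sqrt\delta,\qquad
\chi(c^*xc)\le L\ip{c\Theta}{xc\Theta}=L\,\omega_C(x)\quad(x\ge0).
\]
By (F2) there are $e_j\in C_+$ with $\sum_je_j\le L$ such that
\[
\chi_j(c^*xc)=\ip{p_j}{\Delta_C^{1/4}x\Omega},\qquad
p_j=\Delta_C^{1/4}e_j\Omega\in\mathcal P .
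\]
Vectors of the natural cone have nonnegative inner products, and the $v_j$ are
unit vectors. So for a finite set $F$ of indices, with $e_F=\sum_{j\in F}e_j$,
\begin{align*}
\Big\|\sum_{j\in F}|v_j\rangle\langle p_j|\Big\|_\HS^2
&=\sum_{j,k\in F}\ip{v_j}{v_k}\ip{p_k}{p_j}
\le\sum_{j,k\in F}\ip{p_j}{p_k}\\
&=\sum_{j\in F}\chi_j(c^*e_Fc)\le L\sum_{j\in F}\chi_j(1).
\end{align*}
Thus $T=\sum_j|v_j\rangle\langle p_j|$ converges in Hilbert--Schmidt norm, and
$\|T\|_\HS^2\le\chi(1)^2/\delta$. Both sides of \eqref{T} equal
$\sum_j\chi_j(c^*xc)v_j$. Finally, $TJ_C=J_DT$ because $J_Cp_j=p_j$ and
$J_Dv_j=v_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $B=D'$, and let $\varrho$ be the state of $\Omega$ on $B$. Identify $\cH$ with
$L^2(B)$ so that $\Omega=\varrho^{1/2}$. Since $J_B=J_D$, the $J_D$-fixed vectors
are the self-adjoint elements of $L^2(B)$. We have $\Delta_B=\Delta_D^{-1}$ and
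$\Delta_B^{1/4}b^*\Omega=\varrho^{1/4}b^*\varrho^{1/4}$. So for $x\in D$ and
$b\in B$,
\begin{equation}\label{pair}
\ip{\Omega}{xb\,\Omega}=\ip{\Delta_B^{1/4}b^*\Omega}{\Delta_D^{1/4}x\Omega}
=\psi_{\Delta_D^{1/4}x\Omega}(b).
\end{equation}
Under either hypothesis $\Xi_{A,D}$ is nuclear. By Lemma~\ref{normal} and
\eqref{pair}, $\omega$ is a norm convergent sum of normal product functionals. It
is therefore a normal state on $A\vt B$.

\medskip\noindent
\emph{Claim.} For every $0<\delta<1$ there is a functional $\rho$ satisfying the
hypotheses of Proposition~\ref{density} such that
\begin{equation}\label{claim}
\|\omega^{1/2}-\rho^{1/2}\|\le3\sqrt\delta,\qquad
\alpha(1)\,(1+\|T\|_\HS^2)^{1/2}\le36\,\nu\,\delta^{-1/2}.
\end{equation}

In case (i), write $\Xi_{A,C}=\sum_i\phi_i(\cdot)u_i$ as in Lemma~\ref{normal},
and take $c$ and $T$ from Proposition~\ref{cutoff}. Let $\mathcal E$ be the space
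of $J_C$-fixed vectors. Restricting $T$ to $\mathcal E$ does not change its
Hilbert--Schmidt norm. Define $\rho$ by \eqref{form}. Since $c$ commutes with $B$,
\eqref{T} and \eqref{pair} give
\[
\rho(a\otimes b)=\psi_{T\Xi_{A,C}(a)}(b)=\ip{\Omega}{c^*ac\,b\,\Omega}
=\ip{c\Omega}{ab\,c\Omega}.
\]
By Lemma~\ref{cone}, $\rho$ is positive and the first bound in \eqref{claim}
holds. The left side of the second bound is at most
$5\nu_1(A,C)\cdot\sqrt{26}\,\nu_1(C,D)\,\delta^{-1/2}$.

In case (ii), Lemma~\ref{normal} gives $\Xi_{A,D}=\sum_i\mu_i\varphi_i(\cdot)v_i$,
with normal states $\varphi_i$, self-adjoint unit vectors $v_i$, and numbers
$\mu_i>0$ such that $\Lambda:=\sum_i\mu_i^{2/3}\le5\nu^{2/3}$. Let $(u_i)$ be the
standard basis of the real space $\mathcal E=\ell^2$. Put
$\phi_i=\mu_i^{2/3}\varphi_i$ and $Tu_i=\mu_i^{1/3}v_i$. Then $\alpha$ is
faithful, and $\rho=\omega$ by \eqref{pair}. The left side of the second bound is
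$\Lambda(1+\Lambda)^{1/2}\le5\sqrt6\,\nu$. This proves the claim.

\medskip
By Proposition~\ref{density}, we can apply Proposition~\ref{root} to $\rho$, with
$m\le36\,\nu\,\delta^{-1/2}$. Choose
\[
t=\frac{\delta^{3/4}}{6\sqrt\nu},\qquad\text{so that}\quad
t\le\tfrac16\quad\text{and}\quad t\sqrt m\le\sqrt\delta .
\]
We obtain a vector $\zeta$ with
\[
\|\omega^{1/2}-\zeta\|\le6\sqrt\delta,\qquad
\|\zeta\|_{(4/3)}\le\sqrt\delta\,R,\qquad
R=t^{-1}\exp\big(K_0t^{-1}\log t^{-1}\big).
\]
By \eqref{rank}, $\sum_{n>N}\lambda_n\le49\delta$ for $N=\lceil R^4\rceil$. Taking
$\delta=u/49$ proves \eqref{tail}.

The set of $u\in(0,1)$ with $N(u)=n$ is an interval of length $\lambda_n$. So
$\sum_n\lambda_n\log n=\int_0^1\log N(u)\,du$. Gibbs' inequality, with the
comparison distribution $6/(\pi^2n^2)$, now gives
\[
E(\omega)\le\log\frac{\pi^2}6+2\int_0^1\log N(u)\,du\le K\sqrt\nu\,\log(2\nu).
\qedhere
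\]
\end{proof}

\section{Quantum field theory}

We use the following results.

\begin{itemize}
\item[(a)] A nuclear inclusion of factors with a common cyclic and separating
vector is split \cite[Proposition 5.2]{BDL07}.
\item[(b)] For a M\"obius covariant net, not necessarily local, and intervals
$I\Subset\tilde I$ at inner distance $\ell$, one has
$\nu_1(\cA(I),\cA(\tilde I))\le\Tr e^{-\ell L_0}$
\cite[Propositions 3.1 and 5.3, and Section 6]{BDL07}.
\item[(c)] For every conformal net, $\Tr e^{-sL_0}<\infty$ for all $s>0$
\cite[Theorem B]{HT}.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{B}]
The double cone $\tilde O$ contains a double cone spacelike to $O$. So
$\cA(O)\subset\cA(\tilde O)$ is standard, by locality and the Reeh--Schlieder
property. It is split by (a), or by assumption. Choose a double cone $O_1$ with
$O\Subset O_1\Subset\tilde O$, and apply Theorem~\ref{A}(i) with $C=\cA(O_1)$.
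\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We may assume $I=(-e^{-\ell},e^{-\ell})$ and $\tilde I=(-1,1)$. Let $C$ be the
algebra of $(-e^{-\ell/2},e^{-\ell/2})$. By (b), Theorem~\ref{A}(i) applies with
$\nu\le z^2$, so $E(\omega)\le2Kz\log(2z)$. The local algebras are factors, so the
inclusion is split by (a). For a local net it is standard, and
$S_\cA(I,\tilde I)=E(\omega)$. For a graded-local net the same equality follows
from Lemma~\ref{graded} below. The last assertion follows from (c).
\end{proof}

For graded-local nets, Longo and Xu define the canonical factor by a twisted
formula. We check that it gives the same factor. Let $\Gamma$ be the grading
unitary. Let $Z$ be $1$ on the even subspace $\cH_\ev$ and $-i$ on the odd
subspace, so that $Z^*$ is the Klein transformation of \cite{LX}. Put $A=\cA(I)$
and $D=\cA(\tilde I)$, and let $N=ZA'Z^*\cap D$ be the graded relative commutant.
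The factor used in \cite{LX} is
\[
\hat\cF=A\vee Z^*J_NAJ_NZ .
\]
We use the standard properties of graded-local nets \cite{CKL}. The local algebras
are factors and have the Reeh--Schlieder property. Their modular unitaries are
dilations, which fix only the multiples of $\Omega$. Hence the vacuum state has
trivial centraliser on each local algebra.

\begin{lemma}\label{graded}
If $A\subset D$ is split, then $(A\subset D,\Omega)$ is standard and $\hat\cF=\cF$.
\end{lemma}

\begin{proof}
Let $B=D'$ and $M=A\vee B\cong A\vt B$, which is a factor. The vector $\Omega$ is
cyclic for $N$, and $N$ and $M'$ have the same even part. So the projection
$e\in M$ onto $(M'\Omega)^\perp$ has range in the odd subspace. For odd $y\in M'$
this gives $ye=eye=0$. As $M$ is a factor, either $e=0$ or $M'$ is purely even. In
the second case $\Gamma\in M$. A nonzero slice $s\in A$ of $\Gamma\in A\vt B$ then
satisfies $sa=(\Gamma a\Gamma)s$ for all $a\in A$, so the grading of $A$ is inner.
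The implementing unitary lies in the centraliser of the vacuum state, so it is a
scalar. Then $\Gamma=1$, and again $e=0$. Thus the inclusion is standard.

Identify $\cH$ with $L^2(A)\otimes L^2(B)$ by $W$. Then
$\Gamma=\Gamma_A\otimes\Gamma_B$, where $\Gamma_A,\Gamma_B$ are the canonical
implementations of the gradings. Define $Z_A,Z_B$ from them as above. Let
$\omega_A,\omega_B$ be the restrictions of $\omega$, and put
\[
\eta=\omega_A^{1/2}\otimes\omega_B^{1/2},\qquad
\hat M=A\vee ZBZ^*,\qquad\text{so that}\quad N=Z\hat M'Z^* .
\]
Let $a\in A$ and $b\in B$ have parities $p,q\in\{0,1\}$, and put $\hat b=ZbZ^*$. Then
\begin{equation}\label{twist}
a\hat b=(-1)^{pq}\hat ba,\qquad a\hat b|_{\cH_\ev}=(-i)^q\,ab|_{\cH_\ev}.
\end{equation}
So the even parts of $M$ and $\hat M$ restrict to the same algebra on $\cH_\ev$.
The natural cone of this algebra with respect to $\Omega$ is the even part of the
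natural cone of $(M,\Omega)$, and also of that of $(\hat M,\Omega)$. Hence $\eta$
lies in the natural cone of $(\hat M,\Omega)$. It is cyclic for $\hat M$ by
\eqref{twist}. Therefore it is also separating, and it has the same modular
conjugation $\hat J$ as $\Omega$.

By \eqref{twist}, the Tomita operator of $(\hat M,\eta)$ maps $ab\eta$ to
$(-1)^{q+pq}a^*b^*\eta$. These vectors span a core for the Tomita operators of both
$(M,\eta)$ and $(\hat M,\eta)$. So $\hat J=(-1)^{q+pq}J_A\otimes J_B$ on the
subspace of parities $(p,q)$. Checking the four parities, we find
\[
Z^*J_N=\hat JZ^*=Z\hat J=Z_AJ_A\otimes Z_B^*J_B .
\]
Thus $\hat\cF=(A\vee Z_AA'Z_A^*)\otimes1$, where $A'$ is now the commutant on
$L^2(A)$. The commutant of $A\vee Z_AA'Z_A^*$ is the graded algebra
$A'\cap Z_AAZ_A^*$. Its even elements are scalars. An odd element has the form
$\Gamma_Aa$ with $a\in A$ odd. It commutes with $a^*$, so $aa^*=-a^*a$ and $a=0$.
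Hence $\hat\cF=\BB(L^2(A))\otimes1=\cF$.
\end{proof}

\section{One nuclear inclusion is not enough}

We prove Theorem~\ref{D}. We first give finite-dimensional examples with bounded
nuclear norm and large entropy. A Baire category argument then produces a standard
inclusion.

Let $\cK_1=\cK_2=\ell^2(\mathbb N)$, with basis $(e_i)$, and let $\cH$ be the space
of Hilbert--Schmidt operators on $\cK_1\otimes\cK_2$. Let
$D=\BB(\cK_1\otimes\cK_2)$ act by left multiplication, and let
$A=\BB(\cK_1)\otimes1$. The inclusion $A\subset D$ is split,
$A'\cap D=1\otimes\BB(\cK_2)$, and $B=D'$ consists of the right multiplications.
For a density matrix $\rho$ on $\cK_1\otimes\cK_2$, put
\[
\Xi_\rho(a)=\rho^{1/4}a\rho^{1/4},\qquad
\omega_\rho(a\otimes b)=\Tr(\rho^{1/2}a\rho^{1/2}b).
\]
Thus $\omega_\rho$ is the state \eqref{omega} for $\Omega=\rho^{1/2}$. If $\rho$ is
injective, then $\Xi_\rho=\Xi_{A,D}$.

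Call an operator \emph{finite} if it has finitely many nonzero entries in the
product basis. Let $\mathcal X$ be the closure of the set of pairs
$(\rho,\Xi_\rho)$, with $\rho$ a finite density matrix, in the direct sum of the
trace class and the Banach space of nuclear maps $A\to\cH$. This is a complete
metric space. Since the fourth root is continuous in operator norm, every point of
$\mathcal X$ has the form $(\rho,\Xi_\rho)$. We denote this point by $\rho$.

\medskip\noindent
\emph{Step 1: there are finite $\rho_k$ such that $\Xi_{\rho_k}$ has nuclear norm
at most $\sqrt2$ and $E(\omega_{\rho_k})\to\infty$.}

Let $k\ge2$, $n=2^k-1$ and $d=2^{k-1}$. For nonzero $x,y\in\mathbb F_2^k$, let
$G_{xy}\in\{0,1\}$ be their scalar product modulo $2$. Every row and column of the
real matrix $G$ has $d$ ones. Also $GG^{\mathsf T}=\frac d2(1+\mathbb J)$, where
$\mathbb J$ is the all-ones matrix. Label $n$ basis vectors of $\cK_1$ as $e_x$,
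and $n^2$ basis vectors of $\cK_2$ as $e_{xy}$. The vectors
$\Phi_y=d^{-1/2}\sum_xG_{xy}\,e_x\otimes e_{xy}$ are orthonormal, and for $a\in A$
\[
\ip{\Phi_y}{a\Phi_{y'}}=\delta_{yy'}\,d^{-1}\sum_xG_{xy}\,a_{xx}.
\]
For $\rho_k=\frac1n\sum_y|\Phi_y\rangle\langle\Phi_y|$ we get
\[
\Xi_{\rho_k}(a)=\frac1{d\sqrt n}\sum_xa_{xx}\sum_yG_{xy}|\Phi_y\rangle\langle\Phi_y|,
\qquad
\omega_{\rho_k}=\frac1{nd}\sum_{x,y}G_{xy}\,\alpha_x\otimes\beta_y,
\]
where $\alpha_x(a)=a_{xx}$ and $\beta_y(b)=\ip{\Phi_y}{b\Phi_y}$. The nuclear norm
of $\Xi_{\rho_k}$ is at most $n\sqrt d/(d\sqrt n)\le\sqrt2$. The states $\alpha_x$
have orthogonal supports, and so do the $\beta_y$. Hence the Schmidt coefficients
of $\omega_{\rho_k}^{1/2}$ are the singular values of $G/\sqrt{nd}$. Their squares
are $\frac{n+1}{2n}$, once, and $\frac1{2n}$, with multiplicity $n-1$. So
$E(\omega_{\rho_k})\ge\frac{n-1}{2n}\log(2n)\to\infty$.

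\medskip\noindent
\emph{Step 2: for each $L$, the set $\{\rho:E(\omega_\rho)>L\}$ is open and dense
in $\mathcal X$.}

The map $\rho\mapsto\omega_\rho^{1/2}$ is continuous, by two applications of (F1).
The entropy is a sum of nonnegative continuous functions of this vector, so it is
lower semicontinuous. This proves openness.

Let $\rho_0$ be finite. Place $\rho_k$ on basis vectors of $\cK_1$ and $\cK_2$ that
$\rho_0$ does not use, and put $\rho=(1-\theta)\rho_0+\theta\rho_k$ with
$0<\theta<1$. All cross terms vanish, so
\[
\Xi_\rho=\sqrt{1-\theta}\;\Xi_{\rho_0}+\sqrt\theta\;\Xi_{\rho_k},\qquad
\omega_\rho=(1-\theta)\,\omega_{\rho_0}+\theta\,\omega_{\rho_k}.
\]
Thus $\rho\to\rho_0$ in $\mathcal X$ as $\theta\to0$, uniformly in $k$. The
restrictions of $\omega_{\rho_0}$ and $\omega_{\rho_k}$ to $A$ have orthogonal
supports, and so do their restrictions to $B$. So the Schmidt coefficients of
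$\omega_\rho^{1/2}$ are those of $\sqrt{1-\theta}\,\omega_{\rho_0}^{1/2}$ together
with those of $\sqrt\theta\,\omega_{\rho_k}^{1/2}$. Hence
$E(\omega_\rho)\ge\theta E(\omega_{\rho_k})$. Choosing $\theta$ small and then $k$
large proves density.

\medskip\noindent
\emph{Step 3: for each finite $\zeta\in\cH$ and each $\gamma>0$, the set
$\{\rho:\dist(\zeta,A\rho^{1/2})<\gamma\}$ is open and dense in $\mathcal X$. The
same holds with $A'\cap D$ in place of $A$.}

Openness follows from the continuity of $\rho\mapsto\rho^{1/2}$. Let $\rho_0$ be
finite. Choose $n$ such that $\rho_0=P\rho_0P$ and $\zeta=P\zeta P$, where $P$
projects onto the span of the $e_i\otimes e_j$ with $i,j\le n$. Write
\[
\zeta=\sum_{l,i,j\le n}|g_{lij}\otimes e_l\rangle\langle e_i\otimes e_j|,
\qquad g_{lij}\in\cK_1 .
\]
Choose distinct basis vectors $f_{lij}$ of $\cK_1$ outside $\{e_1,\dots,e_n\}$, and put
\[
V=\sum_{l,i,j\le n}|f_{lij}\otimes e_l\rangle\langle e_i\otimes e_j|,\qquad
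a=\sum_{l,i,j\le n}|g_{lij}\rangle\langle f_{lij}|\otimes1\in A .
\]
Then $aV=\zeta$ and $aP=0$. For $s,\theta>0$ let
\[
R=\rho_0^{1/2}+\theta(P+sV)(P+sV)^*\ge0,\qquad \rho=R^2/\Tr R^2 .
\]
We have $aR=\theta s(\zeta+s\zeta V^*)$. So
$\dist(\zeta,A\rho^{1/2})\le s\|\zeta V^*\|_\HS$, which is less than $\gamma$ for
small $s$, whatever $\theta$ is. Fix such an $s$ and let $\theta\to0$. All these
matrices are supported on one finite set of basis vectors, so the maps $\Xi_\rho$
lie in a fixed finite-dimensional space. Hence $\rho\to\rho_0$ in $\mathcal X$,
which proves density. For $A'\cap D$, exchange the two tensor factors in this
construction.

\medskip\noindent
\emph{Conclusion.}
Apply Baire's theorem to the sets in Steps 2 and 3, with $L$ and $1/\gamma$
positive integers and with $\zeta$ in a countable set of finite operators that is
dense in $\cH$. We obtain a dense set of $\rho\in\mathcal X$ for which
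$E(\omega_\rho)=\infty$ and $\Omega=\rho^{1/2}$ is cyclic for both $A$ and
$A'\cap D$. For such $\rho$ the vector $\Omega$ is cyclic for $D$, so $\rho$ is
injective and $\Omega$ is also separating for $D$. Thus $(A\subset D,\Omega)$ is a
standard split inclusion, and $\Xi_{A,D}=\Xi_\rho$. For the projection $\rho_0$
onto $e_1\otimes e_1$, the map $\Xi_{\rho_0}$ has nuclear norm $1$. Choosing $\rho$
close to $\rho_0$ gives $\nu_1(A,D)<1+\eps$. \qed

\end{document}
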